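\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\Sing}{\operatorname{Sing}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{Mthm}{Main Theorem}

\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Minimal log discrepancies and multiplicity]
{Upper bounds for minimal log discrepancies in terms of multiplicity}
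\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a subvariety of codimension $c$ in a log variety $(Y,B)$.
We show that the minimal log discrepancy of $(Y,B+cX)$ at a point falls
below $\dim X$ by an amount which grows with the multiplicity of $X$.
For nonsingular $Y$ we find the optimal bound. As a corollary, we
determine the largest multiplicity of a normal complete intersection
singularity of given dimension, codimension and minimal log discrepancy.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

\footnotetext[1]{2020 Mathematics Subject Classification.
Primary: 14B05. Secondary: 13H15, 14E18, 14M10.}

The minimal log discrepancy $a(P;Y,B)$ measures the singularity of a
log variety $(Y,B)$ at a point $P$, larger values corresponding to
milder singularities. V.V.~Shokurov~\cite{Sho} predicted that it is at
most $\dim Y$, and that only nonsingular points reach this value.
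For a normal, non-degenerate hypersurface germ
$0\in X\subset\bC^{n+1}$, F.~Ambro~\cite{Am03} proved that
$$
a(0;X)=a(0;\bC^{n+1},X)\le n,
$$
with equality only in the nonsingular case. The inequality comes from
blowing up the origin, which gives more precisely
$a(0;X)\le n-(\mult_0X-1)$.

The adjunction formula was extended to all normal local complete
intersections by Ein, Musta\c{t}\u{a} and Yasuda~\cite{EMY,EM}.
Recently Landi~\cite{Landi} and Liu~\cite{Liu} obtained the lower
semicontinuity of minimal log discrepancies, hence the bound by the
dimension, for all log varieties. Precise inversion of adjunction for
dlt pairs follows~\cite{GNS}, whereas it fails in general~\cite{NS}.
Our aim is to put the multiplicity back into the upper bound, in any
codimension and for any ambient space.

\begin{Mthm}
Let $(Y,B)$ be a log variety, $X\subset Y$ a reduced closed subscheme
and $P\in X$ a closed point. Set
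$$
n=\dim_PX,\qquad c=\dim Y-n\ge1,\qquad e=\frac{\mult_PX}{\mult_PY},
$$
and let $a=a(P;Y,B+cX)$.
\begin{itemize}
\item[(i)] If $Y$ is nonsingular at $P$, then
$$
a\le n-\min\Big\{\sum_{j=1}^c(d_j-1);\ d_j\in\Z_{\ge1},\
\prod_{j=1}^cd_j\ge e\Big\}\le n-c\,(e^{1/c}-1).
$$
\item[(ii)] For arbitrary $Y$,
$$
a\le n-\min\Big\{\delta\in\Z_{\ge0};\
\prod_{k=1}^c\Big(1+\Big\lfloor\frac{\delta}{k}\Big\rfloor\Big)\ge e\Big\}
\le n-\log_4e.
$$
\item[(iii)] For arbitrary $Y$ and any effective $\R$-Cartier
divisor $D$,
$$
a(P;Y,B+D)\le\dim Y-\frac{\mult_PD}{\mult_PY}.
$$
\end{itemize}
\end{Mthm}

The first bound in (i) is optimal. For integers $c\ge1$ and
$\delta\ge0$, write $\delta=qc+r$ with $0\le r<c$, and set
$$
M(c,\delta)=(q+1)^{c-r}(q+2)^r.
$$
This is the largest product of $c$ positive integers with sum
$c+\delta$.

\begin{cor}\label{lci}
\begin{itemize}
\item[(a)] Let $n\ge2$, $c\ge1$ and $0\le\delta\le n$ be integers.
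The largest multiplicity of a normal complete intersection germ
$0\in X\subset\bC^{n+c}$ of dimension $n$ with $a(0;X)=n-\delta$ is
exactly $M(c,\delta)$.
\item[(b)] Let $0\in X$ be a normal complete intersection germ of
dimension $n$, embedding dimension $n+c>n$ and multiplicity $e$. Then
$$
a(0;X)\le n-c\,(e^{1/c}-1)\le n-\log_2e.
$$
If the first inequality is an equality, the tangent cone of $X$ is a
complete intersection of $c$ forms of the same degree. Moreover,
$a(0;X)=n-\log_2e$ if and only if $a(0;X)=n-c$.
\end{itemize}
\end{cor}

The closest earlier work is due to K.~Shibata. He conjectured the
weaker inequality $e\le2^{n-a(0;X)}$, together with its case of
equality, and proved the inequality for canonical complete
intersections of dimension at most five~\cite{Sb14}. It implies
Watanabe's conjecture $e\le2^{n-1}$ for canonical complete
intersections, and the refinement $e\le2^{n-\lceil\lct(\fm)\rceil}$;
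see~\cite[\S1]{Sb19} for Shibata's results on these in dimension at
most $32$, and \cite[\S5]{HMTW} for their relation to $F$-thresholds.
The threshold can be much smaller than the minimal log discrepancy:
for a product of $c$ surface singularities $E_8$ they equal $c/6$ and
$c$. Note also that, for fixed $c$, the optimal bound $M(c,\delta)$ is
polynomial rather than exponential in $\delta$.

If $Y$ is nonsingular and $X$ is any subvariety, $a(P;Y,cX)$ is the
Mather--Jacobian minimal log discrepancy of $X$ \cite{dFD,Ishii}. It
equals $n$ only at nonsingular points, and $n-1$ only at certain double
points~\cite{IR}. Part (i) gives the corresponding restriction on the
multiplicity for all its values. Part (ii) implies
$e\le\binom{c+\delta}{c}$ for $\delta=\lfloor n-a\rfloor$, which is
analogous to the binomial bounds of Helmke~\cite{He} and
Park~\cite{Park}. Part (iii) strengthens the bound
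$a(P;Y,B+D)\le\dim Y$ of~\cite{Landi}. We do not claim that (ii) is
optimal; see Remark~\ref{open}.

In codimension $c\ge2$ the multiplicity is not determined by the
orders of the equations, so the blow up of $P$ is of little use. Part
(i) follows instead from an inequality between multiplicities and
dimensions of jet schemes, valid for all ideals and in any
characteristic (Proposition~\ref{jets}). We prove it by transporting
Pukhlikov's hypertangent divisors~\cite{Pu} to the space of jets. For
(ii) and (iii), we deform the equations so that they vanish to high
order at a nearby nonsingular point (Proposition~\ref{move}). Only
these two parts use the semicontinuity theorem of the preprints
\cite{Landi,Liu}.

\section{Preliminary}

The ground field is $\bC$, except in Section~2. By a log variety we
mean a pair $(Y,B)$, where $Y$ is a normal variety, $B$ is an effective
$\R$-divisor, and $K_Y+B$ is $\R$-Cartier. We write $a(E;Y,B)$ for the
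log discrepancy of a prime divisor $E$ over $Y$. If $X\subsetneq Y$ is
a closed subscheme with ideal $I$, and $t\ge0$, then
$$
a(P;Y,B+tX)=\inf_E\big(a(E;Y,B)-t\ord_EI\big),
$$
where $E$ runs over the prime divisors with center $P$. A negative
infimum is read as $-\infty$. Thus $X$ always enters through its ideal,
even when it has codimension one. The infimum is non-negative exactly
when the pair is log canonical near $P$. In that case it is attained by
a component of $\mu^{-1}(P)$, on any log resolution $\mu$ for which
this fiber is a divisor.

\begin{lem}\label{general}
Let $Y$ be affine, let $X\subset Y$ be a closed subscheme of
codimension $c\ge 1$ containing $P$, and let $f_1,\ldots,f_c$ be general
linear combinations of generators of its ideal $I$. Set
$X_j=(f_1=\cdots=f_j=0)$.
\begin{itemize}
\item[(a)] $X_j$ has pure codimension $j$. If $j<c$, the generic point
of each component of $X_j$ lies outside $X\cup\Sing Y$, and
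$df_1,\ldots,df_j$ are linearly independent there.
\item[(b)] $a(P;Y,B+\sum_i\dv f_i)=a(P;Y,B+cX)$.
\end{itemize}
\end{lem}

\begin{proof}
The linear system is free on $Y\setminus X$, so (a) follows from the
theorems of Bertini and Krull. For (b), take a log resolution $\mu$ of
$(Y,B)$, $I$ and $\fm_P$, and let $F$ be the divisor defined by $I$.
Then $\mu^*\dv f_i=F+H_i$, where the $H_i$ are general members of a
free linear system. Hence $\mu$ is a log resolution of both pairs, and
their crepant pull backs differ by the reduced divisor $\sum_iH_i$. The
latter has no component in common with the crepant pull back of $B+cX$
or with $\mu^{-1}(P)$.
\end{proof}

Assume that $Y$ is nonsingular of dimension $N$ at $P\in X$. Let
$D_i=D_i(X,P)$ be the dimension of the space of $i$-jets of $X$ based
at $P$, so that $D_0=0$ and $D_i\le Ni$. We use the following known
results.

\begin{thm}[\cite{EMY,EM}]\label{emy}
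Let $Y$ be nonsingular of dimension $N$. Then
$$
a(P;Y,tX)\le(N-t)(i+1)-D_i\qquad\text{for all }i\ge0.
$$
If $X$ is a normal local complete intersection of codimension $c$,
then $a(P;X)=a(P;Y,cX)$.
\end{thm}

\begin{thm}\label{known}
Let $(Y,B)$ be a log variety and $0\in T$ a nonsingular curve.
\begin{itemize}
\item[(a)] {\rm(\cite[Theorem 1.1]{Landi}, \cite{Liu})} The function
$P\mapsto a(P;Y,B)$ is lower semicontinuous on the closed points of $Y$.
\item[(b)] {\rm(\cite{Ka})} Let $\tilde D$ be an effective
$\R$-Cartier divisor on $Y\times T$ whose support does not contain
$Y\times0$, and let $D$ be its restriction to $Y\times0$. If $(Y,B+D)$
is log canonical, then $(Y\times T,Y\times0+B\times T+\tilde D)$ is
log canonical near $Y\times0$.
\item[(c)] {\rm(\cite[Remark 2.7]{Am99})}
$a((P,0);Y\times T,B\times T)=a(P;Y,B)+1$.
\end{itemize}
\end{thm}

We denote by $e(\fq)$ the Hilbert--Samuel multiplicity of an ideal
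$\fq$ of finite colength in a local ring of dimension $d$, and set
$\mult_PX=e(\fm_{X,P})$. The notation $\mult_P$ extends linearly to
cycles. Recall from~\cite[Chapters 8, 11]{HS} that $e(\fq)$ depends
only on the integral closure $\overline{\fq}$, that it does not
increase when $\fq$ is enlarged, and that $e(\fq^k)=k^de(\fq)$. If the
residue field is infinite, $\fq$ is integral over a parameter ideal
contained in it. In a Cohen--Macaulay ring the multiplicity of a
parameter ideal is its colength, and raising one parameter to the power
$k$ multiplies it by $k$.

Let $P$ be a closed point of a variety $V$ of positive dimension. The
{\em Rees valuations} of $(V,P)$ are the orders of vanishing along the
prime divisors over $P$ in the normalized blow up of $P$. By Rees'
degree formula~\cite{Rees}, there are positive integers $\lambda_\xi$,
indexed by these valuations, such that for every non-zero $f\in\fm_P$
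\begin{equation}\label{rees}
\mult_P(\dv f)=\sum_\xi\lambda_\xi\,\xi(f),\qquad
\mult_PV=\sum_\xi\lambda_\xi\,\xi(\fm_P).
\end{equation}
The second identity is the first one for a general $f\in\fm_P$.

\section{The jet dimension function}

In this section $k$ is an algebraically closed field of any
characteristic, $P$ is a nonsingular point of an $N$-dimensional
variety $Y$, and $\fm$ is the maximal ideal of $\cO_{Y,P}$. We fix an
ideal $I\subset\fm$, defining a subscheme $X$, and study the function
$i\mapsto D_i=D_i(X,P)$.

\begin{prop}\label{jets}
For every $m\ge1$,
$$
e(I+\fm^{m+1})\le\prod_{i=1}^m\Big(1+\frac1i\Big)^{D_i-D_{i-1}}.
$$
\end{prop}

Both sides depend only on the image of $I$ in $\cO_{Y,P}/\fm^{m+1}$.
For the proof we may therefore take $I$ to be an ideal of
$S=k[x_1,\ldots,x_N]$, and $P=0$. Consider the polynomial ring
$$
A=k[z_{ji};\ 1\le j\le N,\ 1\le i\le m]
$$
with its standard grading and its homogeneous maximal ideal $\fn$.
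We embed $S$ into $A$ by
$$
x_j=z_{j1}+z_{j2}^2+\cdots+z_{jm}^m .
$$
For $f\in I$, let $f=f^{(1)}+f^{(2)}+\cdots$ be the decomposition of
$f$ into homogeneous elements of $A$. Set
$$
\fb_i=(f^{(l)};\ f\in I,\ l\le i)\subset A,\qquad h_i=Ni-D_i
\qquad(0\le i\le m).
$$
This construction has two features.
\begin{itemize}
\item[-] The $x_j$, together with the $N(m-1)$ variables
$z'=(z_{ji})_{i\ge2}$, form another system of coordinates. Thus
$A=S[z']$ and $\fn=(\fm,z')$.
\item[-] The ideal $\fb_i$ has height $h_i$. Indeed, $f^{(l)}$ is the
coefficient of $t^l$ in the value of $f$ on the jet
$x_j(t)=\sum_{\nu=1}^m z_{j\nu}^\nu t^\nu$. So the zero locus of
$\fb_i$ is the preimage, under the finite surjective map
$(z_{j\nu})\mapsto(z_{j\nu}^\nu)$, of the set of $m$-jets of $\bA^N$
at $0$ whose $i$-jet lies on $X$. This set has dimension $D_i+N(m-i)$.
In particular, $0=h_0\le h_1\le\cdots\le h_m$.
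\end{itemize}

\begin{lem}\label{hyper}
There exist $Nm$ polynomials $U_\alpha\in\fn$ whose homogeneous parts
of highest degree form a system of parameters of $A$, and which are of
the following types:
\begin{itemize}
\item[a)] for each $1\le i\le m$, there are $h_i-h_{i-1}$ polynomials
of degree $i$ which belong to $IA+\fn^{i+1}$;
\item[b)] the remaining $Nm-h_m$ polynomials are linear forms.
\end{itemize}
\end{lem}

\begin{proof}
The ideal $\fb_i\subset\fn$ is generated in degrees at most $i$. Hence
any prime ideal containing its degree $i$ part contains $\fb_i$, and
has height at least $h_i$. By prime avoidance, we can choose
successively $h_1$ forms of degree $1$ in $\fb_1$, then $h_2-h_1$ forms
of degree $2$ in $\fb_2$, and so on, in such a way that each new form
raises the height of the generated ideal by one. We complete these
$h_m$ forms to a system of parameters by linear forms.

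Let $G$ be one of the forms of degree $i$ chosen in $\fb_i$. Write
$G=\sum_\beta C_\beta f_\beta^{(l_\beta)}$, where $f_\beta\in I$,
$l_\beta\le i$ and $C_\beta$ is a form of degree $i-l_\beta$. Replace
$G$ by
$$
U=\sum_\beta C_\beta\big(f_\beta^{(1)}+\cdots+f_\beta^{(l_\beta)}\big).
$$
Then $U\in\fn$ has degree $i$, its highest part is $G$, and
$U\equiv\sum_\beta C_\beta f_\beta$ modulo $\fn^{i+1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{jets}]
We compute in two ways with the ideal $\fq=IA+\fn^{m+1}$, localized at
$\fn$. First, $\fq$ is integral over the ideal generated by a parameter
reduction of $I+\fm^{m+1}$ and the $(m+1)$-st powers of the variables
$z'$. Hence
\begin{equation}\label{first}
e(\fq)=(m+1)^{N(m-1)}\,e(I+\fm^{m+1}).
\end{equation}

Next, let $U_\alpha$ be as in Lemma~\ref{hyper}, with highest parts
$G_\alpha$. By induction on the degree, a monomial basis of
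$A/(G_\alpha)_\alpha$ spans $A/(U_\alpha)_\alpha$. Thus the $U_\alpha$
form a system of parameters of $A_\fn$, and
\begin{equation}\label{bezout}
e\big((U_\alpha)_\alpha\big)\le\dim_kA/(G_\alpha)_\alpha
=\prod_{i=1}^m i^{\,h_i-h_{i-1}}.
\end{equation}
Set $w_\alpha=i+1$ if $U_\alpha$ is of type a) and degree $i$, and
$w_\alpha=1$ if it is of type b). In both cases
$U_\alpha\in IA+\fn^{w_\alpha}$ and $w_\alpha\le m+1$. Therefore
$$
U_\alpha^{m+1}\in\overline{I^{m+1}A+\fn^{w_\alpha(m+1)}}
\subset\overline{\fq^{w_\alpha}}.
$$
If $W$ is a common multiple of the $w_\alpha$, the parameters
$U_\alpha^{(m+1)W/w_\alpha}$ all lie in $\overline{\fq^W}$. Comparing
multiplicities, we get
$$
W^{Nm}e(\fq)\le e\big((U_\alpha)_\alpha\big)
\prod_\alpha\frac{(m+1)W}{w_\alpha}.
$$
Together with \eqref{first} and \eqref{bezout}, this gives
$$
e(I+\fm^{m+1})\le(m+1)^N\prod_{i=1}^m
\Big(\frac{i}{i+1}\Big)^{h_i-h_{i-1}}.
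$$
This is the claim, since $m+1=\prod_{i=1}^m(1+\frac1i)$ and
$N-(h_i-h_{i-1})=D_i-D_{i-1}$.
\end{proof}

\begin{cor}\label{ci}
Let $I$ be generated by a regular sequence $f_1,\ldots,f_c$, with
$c\ge1$, and set $n=N-c$. Let $\delta$ be an integer such that
$D_i\le ni+\delta$ for all $i\ge0$. Then $\delta\ge0$ and
$$
\mult_PX\le M(c,\delta).
$$
If equality holds and $\delta=c(d-1)$ for an integer $d$, then the
tangent cone of $X$ is a complete intersection of $c$ forms of
degree~$d$.
\end{cor}

\begin{proof}
Choose $l_1,\ldots,l_n\in\fm$ generating a reduction of the maximal
ideal of $\cO_{X,P}$, so that
$\fm^{\rho+1}\subset(l_1,\ldots,l_n)\fm^\rho+I$ for some $\rho$. Any
valuation $v$ centered at $P$ then satisfies either $v(l_j)=v(\fm)$ for
some $j$, or $v(I)\le(\rho+1)v(\fm)$. By the valuative criterion,
$\fm^{m+1}$ is integral over $I+(l_1^{m+1},\ldots,l_n^{m+1})$ for
$m\ge\rho$. Hence
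$$
e(I+\fm^{m+1})=(m+1)^n\mult_PX\qquad(m\ge\rho).
$$
Set $\delta_i=D_i-ni$ and $\gamma_i=\log(1+\frac1i)$. We have
$\delta_0=0$, so $\delta\ge0$; write $\delta=qc+r$ with $0\le r<c$.
For $m>\max(\rho,q)$, Proposition~\ref{jets} gives
$$
\log\mult_PX\le\sum_{i=1}^m(\delta_i-\delta_{i-1})\gamma_i
=\sum_{i=1}^{m-1}\delta_i(\gamma_i-\gamma_{i+1})+\delta_m\gamma_m .
$$
The last expression is strictly increasing in each $\delta_i$, and
$\delta_i\le\min(ci,\delta)$. Substituting these upper bounds, we
obtain
$$
\log\mult_PX\le c(\gamma_1+\cdots+\gamma_q)+r\gamma_{q+1}
=\log M(c,\delta).
$$

In case of equality, $\delta_i=\min(ci,\delta)$ for all $i\le m$. Let
$\delta=c(d-1)$. Then $D_{d-1}=N(d-1)$, which means that
$I\subset\fm^d$. A $d$-jet at $P$ therefore lies on $X$ if and only if
its linear term is a common zero of the degree $d$ parts of
$f_1,\ldots,f_c$. Since $D_d=N(d-1)+n$, these $c$ forms define a cone
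of dimension $n$. They form a regular sequence, and consequently they
generate the ideal of the tangent cone.
\end{proof}

\section{Moving the center}

The next result bounds a minimal log discrepancy by the orders of
vanishing along a Rees valuation. The log discrepancy of that valuation
plays no role. Approaching a singular point through nonsingular ones is
an idea familiar from the work of Angehrn and Siu~\cite{AS}, and the
large exponent $R$ in the proof is used much as in~\cite{GNS}.

\begin{prop}\label{move}
Let $P$ be a closed point of an affine log variety $(Y,B)$. Let
$f_1,\ldots,f_j$ and $g_1,\ldots,g_k$ be regular functions vanishing at
$P$, where $j,k\ge0$. Let $V\ni P$ be an irreducible component of
$(f_1=\cdots=f_j=0)$, of dimension $p\ge1$. Assume that at the generic
point of $V$ the variety $Y$ is nonsingular, $df_1,\ldots,df_j$ are
linearly independent, and no $g_i$ vanishes. Then, for every Rees
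valuation $\xi$ of $(V,P)$ and all real numbers $b_i>0$,
$$
a\Big(P;Y,B+\sum_{i=1}^j\dv f_i+\sum_{i=1}^kb_i\dv g_i\Big)
\le p-\sum_{i=1}^kb_i
\Big\lceil\frac{\xi(g_i)}{\xi(\fm_P)}\Big\rceil .
$$
\end{prop}

\begin{lem}\label{taylor}
Let $V$ be an affine variety of dimension $p\ge1$, let $V^\circ$ be a
nonsingular dense open subset, and let $\xi$ be a Rees valuation of
$(V,P)$. Let $g_1,\ldots,g_k\in\cO(V)$ be non-zero, and set
$d_i=\lceil\xi(g_i)/\xi(\fm_P)\rceil$. Then there exist a nonsingular
affine curve $0\in T$, a morphism $y:T\to V$ and functions
$\tilde g_i\in\cO(V\times T)$ such that
\begin{itemize}
\item[a)] $y(0)=P$ and $\tilde g_i|_{V\times0}=g_i$;
\item[b)] for $s\ne0$, $y(s)\in V^\circ$ and $\tilde g_i$ vanishes to
order at least $d_i$ at the point $(y(s),s)$ of $V\times T$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\nu:V'\to V$ be the normalized blow up of $P$, let $E\subset V'$
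be the divisor of $\xi$, and set $r=\xi(\fm_P)$. Generators of $\fm_P$
define a finite morphism from $E$ to a projective space. We can thus
find $l_1,\ldots,l_p\in\fm_P$ such that $\xi(l_1)=r$ and the functions
$u_i=l_i/l_1$, $2\le i\le p$, restrict to a transcendence basis of
$\bC(E)$.

Let $Q$ be a general point of $E$. Subtracting multiples of $l_1$ from
$l_2,\ldots,l_p$, we arrange that $u_i(Q)=0$. In a neighborhood of $Q$,
both $V'$ and $E$ are nonsingular, $\dv l_1=rE$, the $u_i$ are
coordinates on $E$, and $\nu$ embeds the complement of $E$ into
$V^\circ$. So $V'$ has analytic coordinates $\tau,u_2,\ldots,u_p$ at
$Q$, with $l_1=\tau^r$. Let $T$ be a small affine neighborhood of
$0:=Q$ in the curve $(u_2=\cdots=u_p=0)$, and let $y=\nu|_T$. For
$s\ne0$, the point $y(s)$ lies in $V^\circ$, and the functions
$l_i-l_i(y(s))$ are local coordinates there.

The derivations $\partial_i=\partial/\partial l_i$ of $\bC(V)$ satisfy
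$$
\tau^r\partial_1=\frac{\tau}{r}\frac{\partial}{\partial\tau}
-\sum_{i\ge2}u_i\frac{\partial}{\partial u_i},\qquad
\tau^r\partial_i=\frac{\partial}{\partial u_i}\quad(i\ge2).
$$
Hence $\partial^\alpha g_i$ is, near $Q$, a holomorphic multiple of
$\tau^{\xi(g_i)-r|\alpha|}$. If $|\alpha|\le d_i-1$, this exponent is
positive. After shrinking $T$, the restriction $c_{i\alpha}$ of
$\partial^\alpha g_i/\alpha!$ to $T$ is therefore a regular function
vanishing at $0$. Define
$$
\tilde g_i(x,s)=g_i(x)-\sum_{|\alpha|<d_i}c_{i\alpha}(s)
\big(l(x)-l(y(s))\big)^\alpha .
$$
Property a) is clear. Near a point $(y(s_0),s_0)$ with $s_0\ne0$,
Taylor's formula shows that $\tilde g_i$ lies in the $d_i$-th power of
the ideal generated by the components of $l(x)-l(y(s))$. This gives b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{move}]
Set $D=\sum\dv f_i+\sum b_i\dv g_i$ and $a=a(P;Y,B+D)$. We may assume
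that $a\ge0$ and, after shrinking $Y$, that $(Y,B+D)$ is log canonical.
Let $V^\circ\subset V$ be the open set where $Y$ is nonsingular and the
$df_i$ are independent. Apply Lemma~\ref{taylor} to the functions
$g_i|_V$. Shrinking $T$, we may assume that the ideal of $0$ is
generated by a function $\sigma$. Each $\tilde g_i$ then lifts to a
function on $Y\times T$, denoted by the same letter, which is congruent
to $g_i$ modulo $\sigma$.

Fix $0<\theta<1$, and an integer $R\ge 1$ such that
$(1-\theta)b_iR\ge a+1$ for all $i$. Make a base change with
ramification index $R$ at a point over $0$, and remove the other points
over $0$. Properties a) and b) are preserved, and now
$\tilde g_i\equiv g_i$ modulo the $R$-th power of the ideal of $0$. Set
$$
\tilde D=\sum\dv f_i+\sum b_i\dv\tilde g_i,\qquad
\Delta=B\times T+\theta\tilde D.
$$
Then $(Y\times T,\Delta)$ is a log variety.

We claim that
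\begin{equation}\label{special}
a((P,0);Y\times T,\Delta)\ge a+1 .
\end{equation}
Let $F$ be a prime divisor with center $(P,0)$. Suppose that
$\ord_F\tilde g_i\ge R$ for some $i$. Since
$(Y\times T,B\times T+\tilde D)$ is log canonical near $(P,0)$ by
Theorem~\ref{known}(b), we get
$$
a(F;Y\times T,\Delta)\ge(1-\theta)\ord_F\tilde D\ge a+1 .
$$
Otherwise $\ord_F\tilde g_i<R\le\ord_F(\tilde g_i-g_i)$, and thus
$\ord_F\tilde g_i=\ord_Fg_i$, for all $i$. By Theorem~\ref{known}(c),
$$
a(F;Y\times T,\Delta)\ge a(F;Y\times T,(B+D)\times T)\ge a+1 .
$$
This proves \eqref{special}.

Now let $s\ne0$. At the nonsingular point $(y(s),s)$ of $Y\times T$,
the functions $f_1,\ldots,f_j$ define $V\times T$, and can be completed
by $p+1$ functions to a system of local coordinates. Choose a positive
integer $w$ with $w\ge d_i$ for all $i$. Consider the weighted blow up
in which the $f_i$ have weight $w$ and the other coordinates have
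weight $1$. Its exceptional divisor has log discrepancy at most
$jw+p+1$ with respect to $B\times T$. By property b), $\tilde g_i$ has
order at least $d_i$ along it. Hence
\begin{equation}\label{nearby}
a((y(s),s);Y\times T,\Delta)\le jw+p+1-\theta\Big(jw+\sum b_id_i\Big).
\end{equation}
By Theorem~\ref{known}(a), the left side of \eqref{special} is at most
that of \eqref{nearby} for general $s$. Therefore
$$
a\le p+(1-\theta)jw-\theta\sum b_id_i,
$$
and we conclude by letting $\theta$ tend to $1$.
\end{proof}

\section{The upper bounds}

\begin{proof}[Proof of the Main Theorem]
In (i) and (ii) we may assume that $a\ge0$, that $Y$ is affine and that
$\dim X=n$. Set $\delta=\lfloor n-a\rfloor$, so that $a\le n-\delta$.
Let $f_1,\ldots,f_c$ and $X_j$ be as in Lemma~\ref{general}.

(i): The scheme $X_c$ is a complete intersection of dimension $n$ at
$P$, and it contains $X$. For every prime divisor $E$ over $Y$ we have
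$c\cdot\ord_E(f_1,\ldots,f_c)\le\sum_i\ord_Ef_i$. Since $B$ is
effective, Lemma~\ref{general}(b) gives
$$
a(P;Y,cX_c)\ge a\Big(P;Y,B+\sum_i\dv f_i\Big)=a .
$$
By Theorem~\ref{emy}, $D_i(X_c,P)\le ni+\delta$ for all $i$.
Corollary~\ref{ci} yields
\begin{equation}\label{sharp}
\mult_PX\le\mult_PX_c\le M(c,\delta).
\end{equation}
So there are positive integers $d_j$ with $\sum(d_j-1)=\delta$ and
$\prod d_j\ge e$, which proves the first inequality. The second is the
inequality of arithmetic and geometric means.

(ii): Define effective cycles $Z_j$, with support $X_j$, by $Z_0=[Y]$
and
$$
Z_j=\sum_Vm_V\dv(f_j|_V)\qquad\text{if}\quad Z_{j-1}=\sum_Vm_V[V].
$$
Let $1\le j\le c$, let $V$ be a component of $X_{j-1}$ through $P$, and
let $\xi$ be a Rees valuation of $(V,P)$. There are finitely many such
valuations, and they depend only on $f_1,\ldots,f_{j-1}$. Choosing the
$f_i$ general one after the other, we may thus assume that
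$\xi(f_i)=\xi(I)<\infty$ for all $i\ge j$, where $I$ is the ideal of
$X$. Set $d=\lceil\xi(I)/\xi(\fm_P)\rceil\ge1$. By Lemma~\ref{general},
Proposition~\ref{move} applies to $V$, with $f_j,\ldots,f_c$ in the
role of the $g_i$ and all $b_i=1$. As $\dim V=n+c-j+1$, it gives
$$
a\le n-(c-j+1)(d-1).
$$
It follows that $\delta\ge0$ and
$$
\frac{\xi(f_j)}{\xi(\fm_P)}\le d\le
1+\Big\lfloor\frac{\delta}{c-j+1}\Big\rfloor .
$$
Summing over all $V$ and $\xi$ by means of \eqref{rees}, we obtain
$$
\mult_PZ_j\le\Big(1+\Big\lfloor\frac{\delta}{c-j+1}\Big\rfloor\Big)
\mult_PZ_{j-1}.
$$
Every $n$-dimensional component of the reduced scheme $X$ occurs in
$Z_c$, so $\mult_PX\le\mult_PZ_c$. Hence
$e\le\prod_{k=1}^c(1+\lfloor\delta/k\rfloor)$, which proves the first
inequality. The second holds because, for any integer $\delta\ge0$,
$$
\prod_{k=1}^c\Big(1+\Big\lfloor\frac\delta k\Big\rfloor\Big)
\le\prod_{k=1}^\delta\Big(1+\frac\delta k\Big)
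=\binom{2\delta}{\delta}\le4^\delta .
$$

(iii): On a small affine neighborhood of $P$, write
$D=\sum b_i\dv g_i$, where $b_i>0$ and the $g_i$ are regular functions
vanishing at $P$. By \eqref{rees}, some Rees valuation $\xi$ of $(Y,P)$
satisfies
$$
\sum b_i\frac{\xi(g_i)}{\xi(\fm_P)}\ge\frac{\mult_PD}{\mult_PY}.
$$
Now apply Proposition~\ref{move} with $j=0$ and $V=Y$.
\end{proof}

\begin{exmp}\label{cone}
Let $n\ge2$, and let $d_1,\ldots,d_c$ be positive integers with
$\delta=\sum(d_j-1)\le n$. Let $X\subset\bC^{n+c}$ be the cone over a
nonsingular complete intersection of multidegree $(d_1,\ldots,d_c)$.
It is normal, of multiplicity $\prod d_j$. The blow up of the vertex is
a log resolution, whose exceptional divisor has log discrepancy
$n+c-\sum d_j$. Hence $a(0;X)=n-\delta$. If the $d_j$ differ from each
other by at most one, then $\mult_0X=M(c,\delta)$.
\end{exmp}

\begin{proof}[Proof of Corollary~\ref{lci}]
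Embed $X$ with codimension $c$ in a nonsingular variety $Y$. By
Theorem~\ref{emy}, $a(0;X)=a(0;Y,cX)$. Thus (a) follows from
\eqref{sharp} and Example~\ref{cone}.

The first inequality in (b) is part (i) of the Main Theorem. Suppose
that it is an equality, and let $\delta$ be the integer $n-a(0;X)$.
Then
$$
(1+\delta/c)^c=e\le M(c,\delta)\le(1+\delta/c)^c .
$$
So $c$ divides $\delta$ and $e=M(c,\delta)$, and the statement on the
tangent cone follows from Theorem~\ref{emy} and Corollary~\ref{ci}.

Since $n+c$ is the embedding dimension, the $c$ equations of $X$ have
order at least two. Therefore $u=e^{1/c}\ge2$. For such $u$ we have
$u-1\ge\log_2u$, with equality only for $u=2$. This gives the second
inequality. It also shows that $a(0;X)=n-\log_2e$ forces $u=2$, hence
$a(0;X)=n-c$. Conversely, if $a(0;X)=n-c$, the first inequality gives
$u\le2$, so that $e=2^c$.
\end{proof}

\begin{rem}
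Only complete intersections attain the bound \eqref{sharp}. Indeed, if
$\mult_PX=\mult_PX_c$, the kernel of $\cO_{X_c,P}\to\cO_{X,P}$ has
support of dimension less than $n$. It vanishes because $\cO_{X_c,P}$
is Cohen--Macaulay.
\end{rem}

\begin{rem}\label{open}
Two questions are not settled here. We do not know whether the bound
in (i) remains true for singular $Y$, with $e=\mult_PX/\mult_PY$; for
$c=1$ it does, since it then coincides with the first bound in (ii).
Also, if $X$ is normal and $\mathbb Q$-Gorenstein but not a local
complete intersection, the Mather--Jacobian invariant bounded in (i)
may be smaller than $a(P;X)$. For such $X$ we obtain no bound on
$\mult_PX$ in terms of $a(P;X)$, a problem raised in
\cite[Conjecture 1.2]{Park}.
\end{rem}

\end{document}
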